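\documentclass[paper=letter,11pt,DIV=14,parskip=half,leqno]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\MC}{\mathrm{MC}}\newcommand{\MT}{\mathrm{MT}}
\newcommand{\MS}{\mathrm{MS}}\newcommand{\PS}{\mathrm{PS}}
\newcommand{\LF}{\mathrm{LF}}\newcommand{\IG}{\mathrm{IG}}
\newcommand{\In}{\mathrm{In}}\newcommand{\Out}{\mathrm{Out}}
\newcommand{\gh}{Z_{\mathrm{gh}}}\newcommand{\fM}{\mathfrak M}
\newcommand{\fs}{\mathfrak s}\newcommand{\sg}{\mathsf g}\newcommand{\st}{\mathsf t}
\newcommand{\bk}{\mathbf k}\newcommand{\bx}{\mathbf x}\newcommand{\cD}{\mathcal D}
\newcommand{\PH}{\mathbb P\mathcal H(\mathbf k)}
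\newcommand{\e}{\varepsilon}\newcommand{\db}{\bar\partial}
\newcommand{\ren}{\int^{\mathrm{ren}}}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Tr}{Tr}

\title{Mating of trees in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a mating-of-trees theorem for closed surfaces of arbitrary positive genus and $\gamma\in(0,\sqrt2]$. Finitely many correlated 2D Brownian paths encode two cycle-rooted forests. We show that their mating is distributed according to Polyakov's path integral: it carries a Liouville field and a compactified imaginary geometry field, and its moduli are weighted by the matter, Liouville and ghost partition functions. On the torus the law of the modulus is an explicit theta series. In higher genus the law of the moduli converges vaguely, as $\gamma\downarrow0$, to the Masur--Veech measure on a stratum of abelian differentials.
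\end{abstract}

\tableofcontents

\section{Introduction}

Liouville quantum gravity (LQG) has two very different descriptions. In Polyakov's path integral \cite{Pol}, a random surface is a point of moduli space together with a Liouville field and a matter field, and the moduli are weighted by a product of three partition functions. This measure was constructed in \cite{DRV} for the torus and in \cite{GRV} for higher genus, and is conjectured there to govern large random maps. In the \emph{mating-of-trees} description \cite{DMS}, the surface is glued from two trees encoded by a 2D Brownian motion. The trees consist of flow lines of a Gaussian free field (GFF) in the sense of imaginary geometry \cite{IG4}, and a space-filling SLE runs between them. This second description is the one which arises directly from bijections for decorated planar maps, such as that of \cite{KMSW}.

The link between the two descriptions is well understood for simply connected surfaces, which have no moduli. For the annulus, Ang, Remy and Sun \cite{ARS} found how to compute the law of the modulus from the law of the two boundary lengths. Di, Holden, Tu and Yu \cite{DHTY} recently proved the first mating-of-trees theorem in a non-simply connected setting, for an annulus crossed by a flow line. In \cite[Section 1.2]{DHTY} they propose to treat surfaces of higher genus, and suggest that a compactified GFF should appear. They also ask whether the limit $\gamma\downarrow0$ is related to Weil--Petersson volumes. The method of \cite{ARS,DHTY} for the modulus is not available here, since a closed surface has several moduli and no boundary lengths.

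In this paper we build closed surfaces of every genus from Brownian paths and prove that their law is Polyakov's measure, including the law of the moduli. We then take the limit $\gamma\downarrow0$ and find flat geometry rather than hyperbolic geometry.

\subsection{Main results and proof outline}

Throughout, $\gamma\in(0,\sqrt2]$. This range contains the parameters of all the discrete models in \cite{DHTY}, as well as the spanning tree value $\sqrt2$. Put
\[
\theta=\frac{\pi\gamma^2}4,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \chi=\frac2\gamma-\frac\gamma2,\qquad \alpha_k=Q-(k+1)\chi .
\]
Let $(L,R)$ be a Brownian motion with $\mathrm{Var}L_s=\mathrm{Var}R_s=2s/\sin\theta$ and correlation $-\cos\theta$. A path of duration $s$ encodes a \emph{quantum cell}. This is a closed topological disk of LQG area $s$, filled by an $\mathrm{SLE}_{16/\gamma^2}$-type curve from a starting point to an ending point. Two \emph{west sides}, of lengths $-\min L$ and $L_s-\min L$, run from these points to a common \emph{west corner}. Two \emph{east sides} are described in the same way by $R$. We sample $s$ from Lebesgue measure and write the law of the cell as $\int_{\R_+^4}\MC(\ell)\,d\ell$, where $\ell$ lists the side lengths.

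Fix $g\ge1$, $n\ge1$ and integers $\bk=(k_1,\dots,k_n)$ with $k_i\ge0$ and $\sum k_i=2g-2$. Let $N=\sum(k_i+1)$.

\begin{definition}
A \emph{tiling} is a finite graph on a closed oriented surface of genus $g$, considered up to orientation-preserving homeomorphism, whose edges are directed and colored west or east, and which satisfies the following conditions.
\begin{enumerate}[(i)]
\item Each vertex is a source or a merge. A \emph{source of order $k$} has $2(k+1)$ edges, all outgoing and of alternating colors. A \emph{merge} has two incoming edges and one outgoing edge, all of one color.
\item There are marked sources $\bx=(x_1,\dots,x_n)$ of orders $\bk$. All other sources have order $0$ and are called \emph{ordinary}.
\item Each face is a disk bounded by four directed paths, arranged like the sides of a cell. Its starting and ending points are sources and its corners are merges.
\end{enumerate}
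A face which starts and ends at the same ordinary source is a \emph{ring}. A tiling is \emph{reduced} if each ordinary source belongs to a ring.
\end{definition}

A ring closes up to an annulus between a west cycle and an east cycle. Given a tiling $\st$, we sample edge lengths from Lebesgue measure, fill each face $F$ by a cell with the resulting side lengths $\ell_F$, and glue the cells according to length. This defines
\begin{equation}\label{eq:MS}
\MT_\st=\frac1{|\mathrm{Aut}\,\st|}\int\prod_F\MC(\ell_F)\prod_ed\ell_e,\qquad
\MS_\bk=\sum_{\st\text{ reduced}}\Big(\prod_{\text{rings }F}\frac1{\mathrm{area}(F)}\Big)\MT_\st .
\end{equation}
In $\MS_\bk$ we forget the ordinary sources, and we write $A$ for the total area. Equivalently (Lemma~\ref{lem:BM}), we take $N$ independent Brownian paths and any number of unrooted ones. Their first coordinates encode a cycle-rooted forest and their second coordinates encode the dual forest. The only constraint is that the two sides of each cycle have equal length, and these sides are glued with a uniform twist.

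A \emph{framing} $\fs$ of a marked Riemann surface $(\Sigma,\bx)$ is a homotopy class of direction fields on $\Sigma\setminus\bx$ with index $-k_i$ at $x_i$. Let $\fM_\bk$ be the moduli space of triples $(\Sigma,\bx,\fs)$. \emph{Polyakov's measure} is
\begin{equation}\label{eq:PS}
\PS_\bk=\gh(d\Sigma,d\bx)\sum_\fs\LF_{\Sigma,\bx}(d\phi)\,\IG_{\Sigma,\bx,\fs}(dh).
\end{equation}
Here $\LF$ is the Liouville field with insertions $\alpha_{k_i}$ at $x_i$, and $\IG$ is the GFF with values in $\R/2\pi\chi\Z$ for which $e^{ih/\chi}$ has class $\fs$. Both include their partition functions. For $g\ge2$, $\gh$ is the ghost determinant times the Weil--Petersson volume and the area elements of the $x_i$. Precise definitions are in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,\sqrt2]$, and let $g$ and $\bk$ be as above.
\begin{enumerate}
\item We have $\MS_\bk[e^{-A}]<\infty$. Almost every sample from $\MS_\bk$ has a unique conformal structure $\Sigma$ compatible with its cells, and carries an LQG field $\phi$ and an imaginary geometry field $h$. The edges are the west-going and east-going flow lines of $h$, and $(\Sigma,\bx,\phi,h)$ determines the Brownian paths and their gluing.
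\item On each connected component of $\fM_\bk$ there is a constant $C\in(0,\infty)$ such that the law of $(\Sigma,\bx,\phi,h)$ under $\MS_\bk$ is $C\,\PS_\bk$.
\end{enumerate}
\end{theorem}

Moving $x_i$ around a loop changes $\fs$ by $k_i$ times the dual cohomology class. Hence $\fM_\bk$ is connected, and there is only one constant, whenever some $k_i=1$. This includes the generic case of $2g-2$ simple saddles. On the torus there are infinitely many components, and we prove that their constants agree.

\begin{theorem}\label{thm:torus}
For $g=n=1$ we have $\MS_{(0)}=C\,\PS_{(0)}$ with a single constant $C$. Given the area, the modulus $\tau$ has the following law on the fundamental domain of $\mathrm{PSL}_2(\Z)$:
\begin{equation}\label{eq:torus}
\frac{3\chi^2}{\pi(1+\chi^2)}\sum_{a,b\in\Z}\exp\Big(-\pi\chi^2\frac{|a+b\tau|^2}{\im\tau}\Big)\frac{d^2\tau}{(\im\tau)^2}.
\end{equation}
\end{theorem}

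Let $\PH$ be the space of holomorphic one-forms with divisor $\sum k_ix_i$, modulo scalars. The horizontal direction field embeds it in $\fM_\bk$, with complex codimension $g-1$. It carries the Masur--Veech measure \cite{Mas,Vee}, induced by Lebesgue measure in period coordinates on forms of area at most one.

\begin{theorem}\label{thm:MV}
Let $g\ge2$, and let $m_\gamma$ be the law of $(\Sigma,\bx,\fs)$ under $\PS_\bk$ at $A=1$. After multiplication by suitable constants, $m_\gamma$ converges vaguely as $\gamma\downarrow0$ to a measure carried by $\PH$. On each connected component of $\PH$ the limit is a positive multiple of the Masur--Veech measure.
\end{theorem}

The proof of Theorem~\ref{thm:main} uses no exact solvability. It rests on the locality of \eqref{eq:MS}. After refining the tiling, we show that a disk made of cells has the same conditional law as in a quantum cone. This gives the conformal structure. It also gives the fields, by a resampling argument of the type used in \cite{ARS,ASY,DHTY}. To find the moduli, we glue one cell both into $\Sigma$ and into the plane, and deform its complex structure at a point. In the plane this is a change of coordinates, which gives an integration by parts formula. On $\Sigma$ the same deformation moves the moduli. Transporting the formula creates a Schwarzian derivative with coefficient $26/12$, which cancels the anomaly of the two fields. What remains is a differential equation that characterizes \eqref{eq:PS}.

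That equation is a form of the Ward identity on a Riemann surface \cite{EO}; see \cite{Dub} for its role in SLE. The idea that the ghost appears through integration by parts for conformal welding is due to Baverez and Jego \cite{BJ}. They treat SLE loops on the sphere and announce work with Sun and Wu on other topologies. The compactified field is closely related to the one in \cite{GKR}, and for $\gamma=\sqrt2$ our pairs of forests are continuum analogs of the Temperleyan forests of \cite{BLR}. The cancellation of determinants behind Theorem~\ref{thm:MV} is familiar from light-cone string theory \cite{DG}.

\subsection{Future directions}
We do not treat $\gamma\in(\sqrt2,2)$, where cells have pinch points and Section~\ref{sec:constr} would need further topological arguments. For $g\ge2$ we do not compare the constants on different components of $\fM_\bk$, and we do not exclude loss of mass at infinity in Theorem~\ref{thm:MV}. It is also natural to expect that oriented maps of genus $g$ with prescribed saddles converge to $\MS_\bk$.

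\subsection*{Convention}
Measures may be infinite, and we use probabilistic language for them. Fields are given in conformal charts, and a change of chart $\psi$ acts by
\begin{equation}\label{eq:cov}
(\phi,h)\mapsto(\phi\circ\psi+Q\log|\psi'|,\ h\circ\psi-\chi\arg\psi').
\end{equation}
Derivatives in complex variables are Wirtinger derivatives. Note that $Q^2-\chi^2=4$.

\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects known results and defines \eqref{eq:PS}. Section~\ref{sec:constr} constructs the surface, Section~\ref{sec:fields} identifies the fields, and Section~\ref{sec:moduli} completes the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:torus} and~\ref{thm:MV} are proved in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Imaginary geometry and quantum cones}
For $k\ge0$, the \emph{cone of order $k$} is the pair of independent fields on $\C$
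\[
\phi=X-\alpha_k\log|z|+c,\qquad h=X'-k\chi\arg z+c'.
\]
Here $X,X'$ are whole-plane GFFs with covariance $-\log|z-w|+O(1)$, $c$ is sampled from Lebesgue measure, and $c'$ is uniform in $\R/2\pi\chi\Z$. In cylinder coordinates the circle averages of $\phi$ form a stationary Brownian motion with drift. Centering this process at its first zero shows that, up to a constant factor, $\phi$ is an $\alpha_k$-quantum cone embedded with a dilation sampled from the Haar measure of $\C^*$. We call this dilation the \emph{Haar parameter}. We use the following facts.

\begin{enumerate}[(F1)]
\item \cite{IG4} The field $h$ has $k+1$ west-going and $k+1$ east-going flow lines from $0$, and one of each from any other given point. A flow line stopped on leaving a domain is a conformally covariant function of the field in that domain. Flow lines are local sets with flow line boundary conditions. They define space-filling curves, which in turn determine $h$.
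\item \cite{DMS,GHMS,FZZ,AY} For $k=0$, the boundary length process of the space-filling curve is a two-sided copy of $(L,R)$. The region filled between two points is the Jordan domain bounded by their flow lines, run until they merge. As a decorated surface it is a function of the corresponding increments of $(L,R)$. The field $h$ in its interior is a conformally covariant function of the curve.
\item \cite[Theorems 1.2--1.5]{DMS} The flow lines from $0$ cut the cone of order $k$, which has weight $(k+1)(4-\gamma^2)$, into $2(k+1)$ independent wedges of weight $2-\gamma^2/2$, glued by length. By (F2), the cone is thus encoded by $2(k+1)$ independent one-sided Brownian motions. We call the corresponding curves \emph{strands}.
\item \cite{RS,JS} An arc of a flow line, away from its endpoints, has dimension less than $2$ and is locally conformally removable.
\end{enumerate}

\subsection{Fields on a closed surface}
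Let $\sg$ be a smooth metric on $\Sigma$, equal to $e^{2\sigma}|dz|^2$ in a chart, with Gauss curvature $K$ and volume $|\Sigma|$. Let $X,X'$ now be independent mean zero GFFs on $\Sigma$, and put $Z_0=(\det{}'(-\Delta)/|\Sigma|)^{-1/2}$. We write $\ren$ for the finite part of an integral over the complement of small geodesic disks around $\bx$. Define mean zero functions by
\[
\Delta u_0=K+2\pi\sum k_i\delta_{x_i},\qquad -\Delta u_1=2\pi\sum(k_i+1)\delta_{x_i}-2\pi N/|\Sigma|,\qquad u=Qu_0+\gamma u_1 .
\]
Then $u\sim-\alpha_{k_i}\log|z-x_i|$ near $x_i$. We define $\LF_{\Sigma,\bx}$ to be the law of $\phi=X+u+Q\sigma+c$, with $c$ sampled from $e^{\gamma Nc}dc$, multiplied by
\[
Z_0\exp\Big(\frac1{4\pi}\ren|du|^2\Big).
\]
This is the Liouville field of \cite{DRV,GRV} without cosmological constant. Its action, in terms of $\varphi=\phi-Q\sigma$, is $\frac1{4\pi}\int(|d\varphi|^2+2QK\varphi)-\sum\alpha_{k_i}\varphi(x_i)$.

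Up to a constant there is a unique $h_\fs$ which is harmonic off $\bx$, such that $h_\fs+k_i\chi\arg(z-x_i)$ is harmonic at $x_i$ and $e^{ih_\fs/\chi}$ has class $\fs$. We have $dh_\fs+\chi{*d\sigma}=\chi(\eta-{*du_0})$ for a harmonic one-form $\eta$ on $\Sigma$. We define $\IG_{\Sigma,\bx,\fs}$ to be the law of $h=X'+h_\fs+c'$, with $c'$ uniform, multiplied by
\[
Z_0\exp\Big(-\frac{\chi^2}{4\pi}\Big(\ren|du_0|^2+\|\eta\|^2\Big)\Big).
\]
Its action is $\frac1{4\pi}\int|dh+\chi{*d\sigma}|^2$. For $t=(\Sigma,\bx,\fs)$, we write $P_t$ for the law of $(\phi,h)$ without the two displayed factors.

We need the gluing property of these Gaussian measures, which follows from the determinant formula of \cite{BFK}; see \cite{GKRV,GKR}. Suppose that smooth metrics $\sg_\e$ agree with $\sg$ outside a compact subset of a disk $B\subset\Sigma\setminus\bx$. Then replacing $\sg$ by $\sg_\e$ multiplies the marginal of $\LF\times\IG$ outside $B$ by
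\begin{equation}\label{eq:J}
J_\e=\frac{\det(-\Delta_{B,\sg})}{\det(-\Delta_{B,\sg_\e})}\,e^{-(S_\e-S_0)} .
\end{equation}
The determinants have Dirichlet boundary conditions, and $S_\e$ is the minimal total action in $B$ with the given boundary values. The difference $S_\e-S_0$ is a quadratic polynomial in these values with smooth kernel. Hence, for each $p<\infty$, $J_\e$ is smooth near $\e=0$ as an $L^p$ function of $(X,X')$.

\subsection{The ghost determinant}
Let $\mu_1,\dots,\mu_d$, with $d=3g-3+n$, be smooth Beltrami differentials representing the complex coordinate directions $t_1,\dots,t_d$ of Teichm\"uller space at $(\Sigma,\bx)$. The operator
\[
\cD(v,a)=\Big(\db v+\sum a_j\mu_j,\ (v(x_i))_i\Big),
\]
acting on vector fields $v$ and on $a\in\C^d$, is invertible. Eliminating the invertible part of $\db$ leaves a map $\cD_0:\ker\db\oplus\C^d\to\mathrm{coker}\,\db\oplus\bigoplus T_{x_i}\Sigma$ of finite-dimensional Hermitian spaces. We set
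\[
|\det\cD|^2=\det{}'(\db^*\db)\,|\det\cD_0|^2,\qquad \gh=|\det\cD|^2\prod d^2t_j .
\]
This is the usual Faddeev--Popov measure \cite{DP}. It depends on $\sg$, but not on the coordinates or the representatives $\mu_j$.

Under $\sg\mapsto e^{2f}\sg$, each of $\LF$, $\IG$ and $\gh$ is multiplied by a factor of the form
\[
\exp\Big(\frac{\mathbf c}{24\pi}\int(|df|^2+2Kf)-2\sum\Delta_if(x_i)\Big).
\]
This follows from the anomaly formulas \cite{Pol,DP} and the explicit factors above. The values of $\mathbf c$ are $1+6Q^2$, $1-6\chi^2$ and $-26$. Those of $\Delta_i$ are $\frac14(Q^2-(k_i+1)^2\chi^2)$, $\frac14((k_i+1)^2-1)\chi^2$ and $-1$. Both triples sum to zero, so $\PS_\bk$ does not depend on the metrics.

Finally, consider a smooth family of such operators, written in unitary frames, whose variation vanishes near $\bx$. The variation formula for zeta determinants \cite{Qui,DP} reads
\begin{equation}\label{eq:Quillen}
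\delta\log|\det\cD|^2=2\re\ \underset{s\downarrow0}{\mathrm{f.p.}}\,\Tr\big(\delta\cD\,\cD^{-1}e^{-s\db\db^*}\big),
\end{equation}
where f.p.\ is the finite part. The variation of $\det\cD_0$ accounts for the finite rank difference between $\cD^{-1}$ and the Green operator of $\db$.

\section{Construction of the curve-decorated surface}\label{sec:constr}

\subsection{Refinement and finiteness}

\begin{lemma}\label{lem:refine}
Given a sample from $\MS_\bk$, take a Poisson process with intensity $\lambda$ times the area measure, and split the cells at its points. Restricted to the event that every ring receives a point, the result has law
\begin{equation}\label{eq:Poisson}
\MS^\lambda_\bk=\sum_{\text{all }\st}\lambda^{\#\{\text{ordinary sources}\}}e^{-\lambda A}\,\MT_\st .
\end{equation}
\end{lemma}

\begin{proof}
A Brownian path with Lebesgue duration, cut at a time sampled from Lebesgue measure, gives two independent such paths. Let $(a_1,b_1)$ and $(a_2,b_2)$ be their west side lengths. If $b_1>a_2$, the original cell has west side lengths $(a_1,b_1-a_2+b_2)$. The new edge has length $a_2$, and it joins the second of these sides at distance $b_2$ from the ending point. This change of variables has Jacobian one. The case $b_1<a_2$ and the east sides are alike. Thus adding a point from the area measure turns $\MT_\st$ into the sum of the measures of all tilings obtained from $\st$ by adding a distinguished ordinary source.

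Apply this identity once for each Poisson point. Then read it backwards to integrate out the original source of each ring. This produces the area of the ring, which cancels its weight in \eqref{eq:MS}.
\end{proof}

In a reduced tiling, we call the $N$ cells which are not rings \emph{principal}. Pass from a cell ending at a source to the cell which starts there and shares its west edge. This arranges the cells into closed \emph{west chains}. Zipping consecutive west sides shows that a chain $f$ borders one side of a west cycle. The cycle has length $|\ell_f|$, where $\ell_f$ is the total increment of $L$ along $f$. East chains are defined in the same way using $R$.

\begin{lemma}\label{lem:BM}
Fix the chains and the way they face each other across cycles. Under $\MS_\bk$, up to a symmetry factor, the paths are independent Brownian paths, with durations sampled from $ds$ for principal cells and from $ds/s$ for rings, weighted by $|\ell_f|\,\delta(\ell_f+\ell_{f'})$ for each facing pair $f,f'$.
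\end{lemma}

\begin{proof}
If $f$ and $f'$ have one cell each, their cycle has two edges. Lebesgue measure on the two edge lengths gives $\ell\,d\ell$ for the sum, and a uniform twist. The change of variables in Lemma~\ref{lem:refine}, applied to one color, reduces longer chains to this case.
\end{proof}

In particular, the marginal law of each path is absolutely continuous with respect to Brownian motion, so \eqref{eq:MS} does not depend on the version of $\MC(\ell)$. Integrating the heat kernel against $ds/s$ shows that a ring with boundary lengths $a,b$ has weight
\begin{equation}\label{eq:ring}
\frac{q_\pm(\log(a/b))}{ab},\qquad q_\pm(y)=\frac{\sin\theta}{2\pi(\cosh y\mp\cos\theta)},
\end{equation}
with the upper sign when $L_sR_s<0$. The Fourier transforms are
\begin{equation}\label{eq:FT}
\hat q_+(x)=\frac{\sinh(\pi-\theta)x}{\sinh\pi x},\qquad \hat q_-(x)=\frac{\sinh\theta x}{\sinh\pi x}.
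\end{equation}
So $q=q_++q_-$ is a probability density.

\begin{proposition}\label{prop:finite}
We have $\MS_\bk[e^{-A}]<\infty$.
\end{proposition}

\begin{proof}
The chains of principal cells come in pairs $f,f'$, each pair separated by some number $j\ge0$ of rings. There are finitely many arrangements of chains and pairs, and we fix one.

By \eqref{eq:ring}, the terms with $j\ge1$ sum to at most the Green function, between $\log|\ell_f|$ and $\log|\ell_{f'}|$, of a random walk with step density $q$. The walk is killed by the factors $e^{-\text{area}}$. Given $a$ and $b$, the area of a ring is at least a constant times $a^2/\mathcal E$, where $\mathcal E$ is a standard exponential variable. So each step from $[0,\infty)$ is killed with probability bounded below. By the gambler's ruin estimate, the expected number of visits to $[y,y+1]$ is $O(1+|y|)$, whatever the starting point. Since $q(y)=O(e^{-|y|})$, the Green function is $O(1+|\log|\ell_{f'}||)$.

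Let $s_f$ be the total duration of the chain $f$. Given the durations, the joint density of the $\ell_f$ is at most a constant times $\prod_fs_f^{-1/2}e^{-c\ell_f^2/s_f}$. The term $j=0$ of a pair therefore contributes $O(\sqrt{s_fs_{f'}}/(s_f+s_{f'}))=O(1)$, and its other terms contribute $O(1+|\log s_{f'}|)$. The product over all pairs is integrable against $\prod_{i\le N}e^{-s_i}ds_i$.
\end{proof}

\subsection{Comparison with the cone}
Poisson points of intensity $\lambda$ also tile the cone of order $k$, with the origin as the only marked source. In either kind of tiling, a \emph{patch} is a union of faces which is a closed disk and contains exactly one marked source, in its interior. We root a patch at a source on its boundary. The sources cut the boundary into \emph{arcs} of alternating colors. Each arc is directed away from both of its ends, so its two \emph{halves} meet at a merge. We call the arc \emph{convex} if the outgoing edge of this merge lies outside the patch, and \emph{concave} otherwise. The \emph{boundary data} $b$ record the order of the marked source and, for each arc, its color, its convexity and the lengths of its halves.

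In the cone, taking a positive number of initial cells from each strand gives a patch whose arcs are all convex. We call such patches \emph{standard}.

\begin{lemma}\label{lem:patch}
Let $P$ be a patch whose marked source has order $k$.
\begin{enumerate}[(a)]
\item If all arcs of $P$ are convex, then its cells are glued as in a standard patch.
\item One can attach cells to the outside of $P$ so as to obtain a patch with only convex arcs. This is possible for an open set of new edge lengths, which depends only on $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give angle $0$ to the sector between the incoming edges at a merge, and angle $\pi$ to all other sectors. By Euler's formula, the boundary of a disk made of faces turns by $2\pi(1+k')$, where $k'$ is the total order of the sources inside. A directed cycle does not turn, so $P$ contains none. The same formula gives
\begin{equation}\label{eq:GB}
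\#\{\text{convex arcs}\}-\#\{\text{concave arcs}\}=2(k+1).
\end{equation}

(a) In each face draw a curve from the starting point to the ending point, and concatenate these curves through the ordinary sources. Each complementary region in $P$ retracts onto a tree of one color. Such a tree has exactly one vertex with no outgoing edge in $P$, and these vertices are the corners of the convex arcs. So each region contains exactly one boundary arc. In particular, no curve closes up.

Suppose that a curve joined two boundary points while avoiding the marked source. There would then be just one arc on each side of it, and the curves from the marked source would have nowhere to end. Hence there are exactly $2(k+1)$ curves, each joining the marked source to the boundary. The tree between two consecutive curves is traced by their cells in order. It is therefore obtained by zipping consecutive sides from their common source, as in the cone.

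(b) If some arc is concave, then by \eqref{eq:GB} there are at least four arcs, and some concave arc $I$ has a convex neighbor $I_1$. Let $I_2$ be its other neighbor. Attach a cell whose two sides of one color are the halves of $I$. Its other two sides run along the adjacent halves of $I_1$ and $I_2$. Choose the first to be longer than the half of $I_1$. Choose the second to be longer than the half of $I_2$ if $I_2$ is convex, and shorter if $I_2$ is concave. The three arcs are then replaced by one arc with the convexity of $I_2$, and we iterate.
\end{proof}

\begin{proposition}\label{prop:factor}
There are measures $\In(b)$ on patches and $\Out(b)$, $\Out_0(b)$ on their exteriors with the following properties. If a patch is chosen from counting measure, then $\MS_\bk^\lambda$ and the tiled cone, viewed modulo embedding, become respectively
\[
\int\In(b)\times\Out(b)\,db\qquad\text{and}\qquad\int\In(b)\times\Out_0(b)\,db .
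\]
Moreover, $\Out_0(b)\ne0$ for almost every $b$ with $\In(b)\neq0$.
\end{proposition}

\begin{proof}
Each half of a boundary arc is subdivided by merges coming from inside and from outside. Sum over their interleavings. Lebesgue measure on the edge lengths then becomes Lebesgue measure on the total length, the inner positions and the outer positions. Every other factor in \eqref{eq:Poisson} belongs to one side, and any patch and exterior with equal boundary data glue to a tiling. This gives the first formula.

In the cone, let $S$ be the smallest standard patch containing $P$. By Lemma~\ref{lem:patch}(a), the exterior of $P$ determines $S\setminus P$. By (F3) and the change of variables in Lemma~\ref{lem:refine}, standard patches have the product law \eqref{eq:Poisson} and are independent of the remaining Brownian increments. By Lemma~\ref{lem:patch}(a) again, every tiled disk with convex arcs occurs. So the same argument applies, with the same $\In(b)$. The last claim follows from Lemma~\ref{lem:patch}(b).
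\end{proof}

\begin{proposition}\label{prop:structure}
Almost every sample from $\MS_\bk$ has a unique conformal structure compatible with its cells. The fields of the cells extend to fields $(\phi,h)$ on $\Sigma$, and the framing of $h$ is determined by the tiling.
\end{proposition}

\begin{proof}
As $\lambda\to\infty$, the diameters of the refined cells tend to zero. Unmarked vertices have degree at most three, so a union of cells has no pinch points away from $\bx$. Consider a closed disk which contains exactly one marked point, in its interior. For large $\lambda$, the cells meeting it form a patch once their holes are filled. By Proposition~\ref{prop:factor}, this patch can be embedded in a cone, which gives a chart and fields in that chart.

The transition maps are homeomorphisms which are conformal off the edges, so they are conformal by (F4). Uniqueness follows in the same way. By (F2), the fields of two charts are related by \eqref{eq:cov} inside each cell. The multiples of $2\pi\chi$ match across an edge, because flow line boundary conditions are conformally covariant. The discrepancy is thus supported on the edges, and it lies in $H^{-\delta}_{\mathrm{loc}}$ for all $\delta>0$. A closed set of dimension less than $2-2\delta$ supports no nonzero element of $H^{-\delta}$ \cite{AH}, so the discrepancy vanishes.

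The boundary conditions also identify the framing. It is that of a direction field which follows the west edges, runs against the east edges, and crosses each face from its east corner to its west corner.
\end{proof}

\section{Characterization of the fields via resampling}\label{sec:fields}

From now on we lift $\MS_\bk$ to Teichm\"uller space, using counting measure on markings. We call a smooth Jordan domain $B\subset\Sigma$ \emph{admissible} if $\bar B$ contains exactly one marked point $x_i$, and $x_i\in B$. Choose a coordinate $z$ on $B$ which vanishes at $x_i$. The kernel $\mathsf K_B$ replaces $\phi+\alpha_{k_i}\log|z|$ and $h+k_i\chi\arg z$ in $B$ by their harmonic extensions plus independent zero boundary GFFs. The measure $P_t$ is reversible for $\mathsf K_B$, and so is the cone when $0\in B\subset\C$.

\begin{proposition}\label{prop:resample}
The conditional measure of $(\phi,h)$ given $t$ under $\MS_\bk$ is reversible for $\mathsf K_B$, for every admissible $B$. The edges are flow lines of $h$, and areas and lengths are those of $\phi$.
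\end{proposition}

\begin{proof}
The \emph{frame} of a patch is its underlying Riemann surface, together with the marked point, the boundary data, and the parametrization of the boundary by LQG length.

In the cone, fix a smooth Jordan domain $\tilde B\ni0$. By (F1) and (F2), the cells which avoid its closure are determined by the fields and the Poisson points outside $\tilde B$. So are the patches which compactly contain $\tilde B$, along with their exteriors and frames. The cone with such a distinguished patch is therefore reversible under resampling the fields, and then the Poisson points, in $\tilde B$.

The embedding of a patch is a function of its frame, its exterior and the Haar parameter. Condition on these, and let $\tilde B$ range over a countable dense family. By Proposition~\ref{prop:factor}, $\In(b)$ is reversible under resampling in any admissible domain which is compactly contained in the patch and chosen as a function of the frame.

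On $\Sigma$, let $n_B$ be the number of patches which compactly contain $B$. Resampling in $B$ changes neither $n_B$ nor the frame, and hence does not change $t$. Weighting the first formula of Proposition~\ref{prop:factor} by $1/n_B$ shows that $\MS^\lambda_\bk$, restricted to $\{n_B\ge1\}$, is reversible. Given the surface, the probability that $n_B\ge1$ and that all rings receive a point tends to one as $\lambda\to\infty$. This proves the first claim.

The map from a cone chart to $\Sigma$ is a function of the frame, the two exteriors and the Haar parameter. Given these, the fields inside the patch are locally GFFs plus their singularities and harmonic functions. The second claim thus follows from covariance under deterministic conformal maps.
\end{proof}

Flow lines from $\bx$ and from a dense set of typical points recover all cells, so part~1 of Theorem~\ref{thm:main} is proved.

\begin{proposition}\label{prop:fields}
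There is a locally finite measure $m$ such that $\MS_\bk=\int P_t\,m(dt)$.
\end{proposition}

\begin{proof}
Cover $\Sigma$ by admissible domains $B_1,\dots,B_l$, and let $\mathsf K$ resample in them in turn. Run $\mathsf K$ from two initial conditions, using the same noise. At step $j$, the difference of the two runs is replaced in $B_j$ by its harmonic extension; call this operation $\mathsf H_j$. By induction and local boundary regularity, the difference after step $j$ is in $H^1_{\mathrm{loc}}(B_1\cup\dots\cup B_j)$. So the final difference is a deterministic $f\in H^1(\Sigma;\R^2)$.

Let $(\varrho_j)$ be a partition of unity subordinate to $(B_j)$, and put $f_j=(\varrho_1+\dots+\varrho_j)f$. Shifting the $j$th noise by $f_j-\mathsf H_jf_{j-1}\in H^1_0(B_j)$, for each $j$, shifts the output by $f$. By the Cameron--Martin theorem, the laws of the two outputs are equivalent. Since $P_t\mathsf K=P_t$, they are equivalent to $P_t$.

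By Proposition~\ref{prop:resample}, the conditional measure of $\MS_\bk$ therefore has a density with respect to $P_t$. Both measures are reversible for each $\mathsf K_{B_j}$, so the density is preserved by each step. It is then preserved by $\mathsf K$, and hence is constant. Finally, $P_t[e^{-A}]$ is locally bounded below, so $m$ is locally finite by Proposition~\ref{prop:finite}.
\end{proof}

\begin{lemma}\label{lem:positive}
For every $t$, under $P_t$, the flow lines from $\bx$ and from sufficiently many independent uniform points form a tiling. Moreover, $m$ charges every component of $\fM_\bk$.
\end{lemma}

\begin{proof}
In a chart, $h$ is absolutely continuous with respect to the field of a cone. A cell is a Jordan domain bounded by flow lines from two sources and containing no other source, which is a local property. In the cone, the cells meeting a given compact set become small as the points become dense, since the strands are continuous. So the local tilings eventually fit together. The resulting $\st$ has $\MT_\st\ne0$. By Lemma~\ref{lem:refine} and Proposition~\ref{prop:structure}, it contributes to the component of $t$.
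\end{proof}

\section{Law of the moduli}\label{sec:moduli}

\subsection{Variation of the complex structure at a point}
Fix a framed surface $\Sigma_0$ and a point $w_0$ which lies inside a principal cell with positive probability. Let $U\subset\Sigma_0\setminus\bx$ be a small coordinate disk around $w_0$. Parametrize the nearby surfaces $\Sigma_t$, $t\in\C^d$, by changing the complex structure away from $\bar U\cup\bx$. Choose metrics $\sg_t$ which are Euclidean in $U$.

For $w\in U$, let $\nu$ be a smooth function which is radial about $w$, is supported in a small disk $B=B(w,r)$, and has integral $\pi$. We deform the metric in $B$ to $|d\zeta+\e\nu\,d\bar\zeta|^2/(1-|\e\nu|^2)$. Let $(v_w,V_w)=\cD^{-1}(\nu,0)$. To first order, $\mathrm{id}+\e v_w$ maps the deformed surface conformally onto $\Sigma_{t+\e V_w}$. On $U$, outside the support of $\nu$,
\[
v_w(\zeta)=\frac1{\zeta-w}+\Lambda(\zeta,w),
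\]
where $\Lambda$ is holomorphic on $U\times U$. Put
\[
\rho(w)=(2\partial_1+\partial_2)\Lambda(w,w).
\]
A quadratic differential which vanishes on an open set is zero. By duality, the vectors $V_w$ span $\C^d$ as $w$ ranges over any open set.

Let $D$ be a simply connected domain, let $f$ map it conformally to the unit disk, and let $\phi_D,h_D$ be the harmonic extensions of the fields from $\partial D$. For a cell, these are the limits of the harmonic extensions along an exhaustion. Define
\[
T_D=Q\partial^2\phi_D-(\partial\phi_D)^2+i\chi\partial^2h_D-(\partial h_D)^2+\tfrac16\mathcal Sf,
\]
where $\mathcal Sf=f'''/f'-\frac32(f''/f')^2$ is the Schwarzian derivative. Since $\frac12(Q^2-\chi^2)+\frac16=\frac{13}6$, the change of chart \eqref{eq:cov} acts by
\begin{equation}\label{eq:T}
T_D\mapsto\psi'^2\,T_D\circ\psi+\tfrac{13}6\mathcal S\psi .
\end{equation}
If $B\subset D$, the Dirichlet Green functions satisfy $\partial_1\partial_2(G_D-G_B)(w,w)=-\frac1{12}\mathcal Sf(w)$. By the Markov property, when $D$ is the interior of a cell,
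\begin{equation}\label{eq:cond}
\mathbb E[\,T_B(w)\mid D,\text{ the fields outside }D\,]=T_D(w).
\end{equation}

\begin{lemma}\label{lem:var}
For this deformation, at $\e=0$, we have $\partial_\e J_\e=-T_B(w)$ and $\partial_\e\log|\det\cD|^2=-\rho(w)$.
\end{lemma}

\begin{proof}
The volume form does not change. To first order, $|d\varphi|^2$ changes by $-8\re(\e\nu(\partial\varphi)^2)$ and $K$ changes by $4\re(\e\partial^2\nu)$. In the deformed orthonormal frame, the connection form which replaces $*d\sigma$ is $2\im(\e\,\partial\nu\,d\bar\zeta)$. Since harmonic extensions minimize the action,
\[
\partial_\e S_\e=\frac1\pi\int\nu\,\big(Q\partial^2\phi_B-(\partial\phi_B)^2+i\chi\partial^2h_B-(\partial h_B)^2\big)=T_B(w).
\]
The last step is the mean value property. The determinant in \eqref{eq:J} depends only on $|\e|$, by rotation invariance. This proves the first formula.

In unitary frames, $\db$ changes by $\e(\partial\nu-\nu\partial)$. On $U\times U$, the kernel of $\cD^{-1}$ is $\pi^{-1}((\zeta-\xi)^{-1}+\Lambda(\zeta,\xi))$. The singular part contributes the same to \eqref{eq:Quillen} as in the Euclidean plane, which is zero by rotation invariance. The regular part contributes
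\[
\frac1\pi\int\big(\Lambda(\xi,\xi)\,\partial\nu-\nu\,\partial_1\Lambda(\xi,\xi)\big)d^2\xi=-\frac1\pi\int\nu\rho=-\rho(w).\qedhere
\]
\end{proof}

\subsection{The Ward identity}
Let $D$ be the interior of the principal cell containing $w$. It is a component of the complement of the flow lines from $\bx$. We use test functions
\[
\Phi(w)=F(t,w)H(w),\qquad H(w)=\beta\big(\log\mathrm{CR}(D,w),\ \phi_D(w)\big),
\]
where $\mathrm{CR}$ is the conformal radius, and $H=0$ if there is no such cell. The function $\beta\ge0$ is smooth and compactly supported, and is chosen so that $P_0[H(w_0)]>0$. The function $F$ is smooth and supported near $(0,w_0)$. Since $\Sigma\setminus\bx$ is hyperbolic, a normal families argument gives $r>0$ such that $B(w,3r)\subset D$ whenever $\Phi(w)\ne0$, before or after a small deformation.

The deformation at $w$ therefore acts on $\Phi$ through the fields outside $B$. We write $Y_w\Phi$ for the resulting derivative $\partial_\e$ at $\e=0$, with the coordinate of the argument $w$ held fixed.

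We record why the derivatives below may be taken under the integral sign. The changes of $\mathrm{CR}$ and $\phi_D$ are given by Dirichlet problems with sources in $B$. They are smooth in $\e$, with derivatives bounded by a constant times $1+O$, where $O$ is the oscillation of $(\phi_D,h_D)$ on $B(w,2r)$. The measure $P_t$ restricted to $\{H(w)\ne0\}$ is finite, and $O$ has Gaussian tails under it. Indeed, the harmonic extensions are conditional expectations of averages of the fields, and integration over $c$ leaves an exponential of one of them. These bounds are locally uniform in $t$, and $m$ is locally finite.

\begin{proposition}\label{prop:Ward}
Both $\mu=\PS_\bk$ and $\mu=\MS_\bk$ satisfy
\begin{equation}\label{eq:Ward}
\mu\Big[\int_U\big(Y_w\Phi-(T_D+\rho)\Phi\big)\,d^2w\Big]=0 .
\end{equation}
\end{proposition}

\begin{proof}
For each small $\e$, the deformed surfaces give another local parametrization of Teichm\"uller space by $t$. We may compute $\PS_\bk[\Phi(w)]$ in any of these. Differentiating in $\e$ and using Lemma~\ref{lem:var} and \eqref{eq:cond} gives \eqref{eq:Ward} for $\PS_\bk$. We treat $\MS_\bk$ in three steps.

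\emph{Step 1: the plane.} Take the cone of order $0$, and let $D$ be the interior of the cell filled during $[0,s]$, with $s$ sampled from Lebesgue measure. Equivalently, the ending point is sampled from the area measure. Deform at a point $z\in D$, and write $Y_z^0$ for the derivative. The deformed plane is uniformized by a deterministic map which fixes $0$ and equals, to first order and outside the support of $\nu$,
\[
\zeta\mapsto\zeta+\e\Big(\frac1{\zeta-z}+\Lambda_0(\zeta,z)\Big),\qquad \Lambda_0(\zeta,z)=\frac1z .
\]
Thus $\rho_0(z):=(2\partial_1+\partial_2)\Lambda_0(z,z)=-z^{-2}$. Pulling back the cone by this map multiplies the law of the fields outside $B$ by $J_\e/\mathbb EJ_\e$. The normalization holds because both laws are probability measures modulo $c$, with Lebesgue measure for $c$. Moreover
\[
\mathbb ET_B(z)=\tfrac\gamma2\big(Q-\tfrac\gamma2\big)z^{-2}=-\rho_0(z).
\]
Write $T^0_D$ for $T_D$ in the plane. By Lemma~\ref{lem:var} and \eqref{eq:cond}, the expression
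\begin{equation}\label{eq:plane}
Y^0_z\Psi-(T_D^0+\rho_0)\Psi
\end{equation}
has integral zero under the cone. This holds for test functions $\Psi$ of $D$ and the fields outside $D$ which satisfy support and derivative bounds as above.

\emph{Step 2: one cell in two surfaces.} Distinguish a principal cell of $\MS_\bk$, using counting measure. By \eqref{eq:MS} and Lemma~\ref{lem:BM}, the resulting measure can be obtained by first sampling this cell from $\int\MC(\ell)d\ell$, and then sampling everything else from a measure which depends only on $\ell$. We use the cell of Step 1 for this purpose. This couples the cone with $\MS_\bk$ in such a way that the Haar parameter is independent of $\Sigma$ and its fields.

Let $w=\psi(z)$ be the conformal map between the two copies of $D$. A deformation in the plane preserves $\ell$ and the lengths along $\partial D$. By the uniqueness in Proposition~\ref{prop:structure}, it deforms $\Sigma$ by the pushforward of $\nu$ under $\psi$. To first order, a Beltrami differential acts only through its pairing with holomorphic quadratic differentials, which here is $\pi$ times evaluation at the center. Hence $Y_z^0=\psi'(z)^2Y_w$.

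Multiply $\Phi$ by $\beta_0(\log|\psi'(z)|)$, where $\beta_0$ is a smooth bump function of integral one. Up to a constant factor, this leaves the left side of \eqref{eq:Ward} unchanged. Indeed, the additional term is $\beta_0'(\log|\psi'|)$ times a quantity which does not involve the Haar parameter, so it integrates to zero. With this factor, Koebe's distortion theorem bounds the derivatives of $\psi$ and gives a disk of fixed radius around $z$ in $D$. So Step 1 applies to
\[
\Psi(z)=\Phi(\psi(z))\,\overline{\psi'(z)}/\psi'(z),\qquad\text{for which}\qquad \Psi\,d^2z=\psi'^{-2}\Phi\,d^2w .
\]

\emph{Step 3: change of variables.} Compare the two uniformizations. Under $Y_z^0$, the conjugate $\bar\psi$ does not vary, and $\psi(\zeta)$ has derivative
\[
\dot\psi(\zeta)=\psi'(z)^2\Big(\frac1{\psi(\zeta)-w}+\Lambda(\psi(\zeta),w)\Big)-\psi'(\zeta)\Big(\frac1{\zeta-z}+\Lambda_0(\zeta,z)\Big).
\]
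The poles cancel. Taylor expansion at $\zeta=z$ gives
\[
\dot\psi=\psi'^2\Lambda-\psi'\Lambda_0-\tfrac32\psi'',\qquad
\dot\psi'=\psi'^3\partial_1\Lambda-\psi'\partial_1\Lambda_0-\psi''\Lambda_0+\frac{\psi''^2}{4\psi'}-\tfrac23\psi''',
\]
with $\Lambda$ and $\Lambda_0$ evaluated on the diagonal. By the chain rule and integration by parts in $w$,
\[
\int Y_z^0\Psi\,d^2z=\int\Big(Y_w\Phi+\frac{\dot\psi}{\psi'^2}\partial_w\Phi-\frac{\dot\psi'}{\psi'^3}\Phi\Big)d^2w=\int(Y_w\Phi-\Xi\,\Phi)\,d^2w,
\]
where
\[
\Xi=\partial_w\Big(\frac{\dot\psi}{\psi'^2}\Big)+\frac{\dot\psi'}{\psi'^3}
=\rho-\frac{\rho_0}{\psi'^2}-\Big(\frac32+\frac23\Big)\frac{\psi'''}{\psi'^3}+\Big(3+\frac14\Big)\frac{\psi''^2}{\psi'^4}
=\rho-\frac{\rho_0+\frac{13}6\mathcal S\psi}{\psi'^2}.
\]
This Schwarzian derivative cancels the one in \eqref{eq:T}. For each configuration we obtain
\[
\int\big(Y_z^0\Psi-(T_D^0+\rho_0)\Psi\big)d^2z=\int\big(Y_w\Phi-(T_D+\rho)\Phi\big)d^2w .
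\]
The left side has integral zero by \eqref{eq:plane}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove part 2. Write $\PS_\bk=\int P_t\,p(t)dt$, with $p$ smooth and positive, and put
\[
a_0(t,w)=P_t[H(w)],\qquad a_1(t,w)=P_t[Y_wH-(T_D+\rho)H].
\]
Every small change of $t$ can be realized by a deformation supported in $B(w_0,r)$, so $a_0$ is smooth by \eqref{eq:J}. View $V_w$ as a derivation in $t$. By Lemma~\ref{lem:var}, $a_1$ is $V_wa_0$ plus a smooth multiple of $a_0$, so it is smooth as well. Proposition~\ref{prop:Ward} says that
\[
\iint(a_0V_wF+a_1F)\,d^2w\,m(dt)=0
\]
for all $F$, and that the same holds with $p(t)dt$ in place of $m$. The latter statement means that $pa_1=\mathrm{div}(pa_0V_w)$. The former then says that the distribution $m/p$ annihilates $\int\mathrm{div}(pa_0FV_w)\,d^2w$.

Since $a_0>0$ near $(0,w_0)$, we conclude that $V_w(m/p)=0$ near $t=0$ for all $w$ near $w_0$. These vectors span $\C^d$ and $m/p$ is real, so $m/p$ is locally constant. The constant is positive by Lemma~\ref{lem:positive}. Both measures are invariant under the mapping class group, so it depends only on the component of $\fM_\bk$.
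\end{proof}

\section{The torus and the semiclassical limit}\label{sec:app}

\subsection{Law of the modulus of the torus}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Use the flat metric of unit area. Then $\gh$ is proportional to $\det{}'(-\Delta)\,d^2\tau/(\im\tau)^2$, and this determinant cancels $Z_0^2$. Framings are indexed by $(a,b)\in\Z^2$, with $\|\eta\|^2=4\pi^2|a+b\tau|^2/\im\tau$. By Girsanov's theorem and translation invariance, the insertion $\alpha_0=\gamma$ amounts to weighting $X+c$ by its area, with $c$ sampled from Lebesgue measure. This makes the law of $A$ a fixed multiple of Lebesgue measure for every $\tau$.

So under $\PS_{(0)}$ the law of $(\tau,a,b)$ given $A$ is proportional to the summand in \eqref{eq:torus}. The components of $\fM_{(0)}$ are indexed by $l=\gcd(a,b)\ge0$. Omitting the prefactor and unfolding the fundamental domain, we find their masses
\[
z_0=\frac\pi3,\qquad z_l=2\int_0^\infty e^{-\pi\chi^2l^2/y}\frac{dy}{y^2}=\frac2{\pi\chi^2l^2}\quad(l\ge1).
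\]
They sum to $\frac\pi3(1+\chi^{-2})$. By Theorem~\ref{thm:main}, it suffices to show that $\MS_{(0)}$ gives the same ratios $z_l/z_0$.

If we divide by $A$ and forget $x_1$, a sample from $\MS_{(0)}$ becomes a necklace of $2j$ rings, $j\ge1$. There are $2j$ ways to choose a west cycle and a direction around the necklace. Record on each cycle the orientation $\pm$ of the direction field from Proposition~\ref{prop:structure}. A ring with weight $q_+$ preserves this sign, and a ring with weight $q_-$ reverses it. In the second case the field turns by $\pm\pi$, passing through the direction which points to the west cycle. The total rotation around the necklace is $\pm2\pi l$.

Give the weight $e^{i\omega l'}$ to the total rotation $2\pi l'$. By \eqref{eq:ring}, Fourier inversion and scale invariance, the generating function of the masses is proportional to
\[
\sum_{j\ge1}\frac1j\int_0^\infty\Tr(M_\omega M_{-\omega})^j\,dx=-\int_0^\infty\log\det(1-M_\omega M_{-\omega})\,dx,\quad
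M_\omega=\begin{pmatrix}\hat q_+&\hat q_-e^{-i\omega/2}\\ \hat q_-e^{i\omega/2}&\hat q_+\end{pmatrix}.
\]
From \eqref{eq:FT} we get $\hat q_+^2=1+\hat q_-^2-2\hat q_-\cosh(\pi-\theta)x$. Hence the determinant equals
\[
2\hat q_-^2\big(\cosh2(\pi-\theta)x-\cos\omega\big)=\Big(\frac{1-e^{-2\theta x}}{1-e^{-2\pi x}}\Big)^2\,\big|1-e^{-2(\pi-\theta)x+i\omega}\big|^2 .
\]
Expanding the logarithms, the generating function is
\[
\frac{\pi(\pi-\theta)}{6\theta}+\sum_{l\ge1}\frac{\cos l\omega}{(\pi-\theta)l^2}.
\]
Since $\chi^2=(\pi-\theta)^2/(\pi\theta)$, the ratio of the $l$th coefficient to the constant term is $6/(\pi^2\chi^2l^2)=z_l/z_0$.
\end{proof}

\subsection{Semiclassical limit}

\begin{proof}[Proof of Theorem~\ref{thm:MV}]
\emph{Step 1: concentration.} Let $A_0$ be the LQG area when $c=0$. Integrating over $c$ shows that $m_\gamma$ is proportional to
\[
\gh Z_0^2\,\mathbb E[A_0^{-N}]\exp\Big(\frac1{4\pi}\ren\big(4|du_0|^2+2Q\gamma\langle du_0,du_1\rangle+\gamma^2|du_1|^2\big)\Big)\,e^{-\chi^2\|\eta\|^2/4\pi}.
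\]
As $\gamma\downarrow0$ we have $Q\gamma\to2$, and $A_0\to\int e^{2u_0}$ in probability. The negative moments of $A_0$ are bounded by Jensen's inequality. Thus, apart from its last factor, this density converges locally uniformly to the smooth positive density
\[
p_0=\gh Z_0^2\Big(\int e^{2u_0}\Big)^{-N}\exp\Big(\frac1\pi\ren\big(|du_0|^2+\langle du_0,du_1\rangle\big)\Big).
\]
Being a limit of metric-independent densities, $p_0$ does not depend on $\sg$. Moreover, $\eta=0$ exactly when $\omega=e^{\sigma+u_0-ih_\fs/\chi}dz$ is holomorphic, that is, on $\PH$. Since $\chi\to\infty$, we can conclude by Laplace's method once we know $p_0$ and $d\eta$ along $\PH$.

\emph{Step 2: cancellation of determinants.} Let $\omega$ vary in a small open subset of the stratum. Choose coordinates with $\omega=z^{k_i}dz$ near $x_i$. Take $\sg=|\omega|^2$ outside small disks around the $x_i$, and a fixed smoothing inside. Then $u_0=\tilde u-\bar u$, where $\tilde u$ is a fixed function supported in the disks and $\bar u$ is its mean. By Green's formula, $\ren\langle du_0,du_1\rangle$ is a constant minus $2\pi N\bar u$. Hence $p_0$ is a constant times $\gh Z_0^2\,\mathrm{Area}(\omega)^{-N}$.

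Choose the $\mu_j$, and the variations of $\omega$, to vanish near the disks. The map $v\mapsto f=\omega(v)$ is unitary outside the disks. For data supported there, it intertwines $\cD^{-1}$ with the inverse of
\[
\cD'(f,a)=\Big(\db f+\sum a_j\mu_j\omega,\ \big(\partial^lf(x_i)\big)_{i,\,0\le l\le k_i}\Big).
\]
The two heat kernels agree there to all orders in small time. So \eqref{eq:Quillen} gives the same variation for $\cD$ and $\cD'$, and $|\det\cD|^2/|\det\cD'|^2$ is constant.

Now $|\det\cD'|^2$ is a constant times $Z_0^{-2}$ times a finite-dimensional determinant. To describe the latter, identify the tangent space of $\fM_\bk$ with $\mathcal V=H^1(\mathcal O(-\sum(k_i+1)x_i))$ by $\mu\mapsto\mu\omega$. There are exact sequences
\[
0\to\mathcal J\to\mathcal V\to\mathcal W\to0,\qquad 0\to\C^n/\C\to\mathcal W\to H^{0,1}\to0,
\]
where $\mathcal W=H^1(\mathcal O(-\sum x_i))$, and $\mathcal J\cong\C^{2g-2}$ is the space of $k_i$-jets at the $x_i$ without constant term. We obtain that $p_0$ is a constant times $\mathrm{Area}(\omega)^{-N}\,\mathrm{vol}_{\mathcal J}\,\mathrm{vol}_{\mathcal W}$. The volumes are defined by the coordinates on $\mathcal J$ and $\C^n/\C$, and by the $L^2$ norm on $H^{0,1}$.

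\emph{Step 3: the normal directions.} Period coordinates take values in $H^1(\Sigma,\bx;\C)$, which is an extension of $\mathcal W$ by $H^{1,0}$. The integer lattice of $H^1(\Sigma,\R)$ has constant covolume in the $L^2$ norm. So the Masur--Veech measure on $\PH$ is a constant times
\begin{equation}\label{eq:MV}
\mathrm{Area}(\omega)^{-N}\,\mathrm{vol}_{\mathcal L}\,\mathrm{vol}_{\mathcal W},
\end{equation}
where $\mathcal L=H^{1,0}/\C\omega$ has the quotient $L^2$ norm. The tangent space of $\PH$ maps onto $\mathcal W$. It meets $\mathcal J$ in a copy of $\mathcal L$, with a form sent to the jets of its local primitives.

On $\mathcal J$ consider the symmetric pairing $\langle f,f'\rangle=\sum_i\mathrm{Res}_{x_i}(df\,df'/\omega)$. It is nondegenerate, with constant matrix in our coordinates. By the residue theorem $\mathcal L$ is isotropic, and it has dimension $g-1$. So the pairing identifies $\mathcal J/\mathcal L$ with the dual space $\mathcal L^*$, and $\mathrm{vol}_{\mathcal J}$ is a constant times $\mathrm{vol}_{\mathcal L}\,\mathrm{vol}_{\mathcal L^*}$.

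The form $\eta$ is the holonomy of the flat unitary line bundle $T^*\Sigma(-\sum k_ix_i)$. A vector $f\in\mathcal J$ reglues the disks by the vector fields $f/\omega$. The Lie derivative of $\omega$ along them is $df$, so this bundle varies by the cocycle $df/\omega$. By Serre duality, $\|d\eta(f)\|$ is a constant times the norm of $\langle f,\cdot\rangle$ in $\mathcal L^*$.

Thus $\|\eta\|^2$ is nondegenerate in the directions normal to $\PH$. The Gaussian integral over these directions, against $\mathrm{vol}_{\mathcal L^*}$, is a constant times $\chi^{-(2g-2)}$. The remaining factor of $p_0$ is \eqref{eq:MV}, up to a positive factor which is locally constant on $\PH$.
\end{proof}

\end{document}
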